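\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\mathfrak d}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\hU}{\widehat U}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Duflo isomorphism and the cohomology of quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Duflo theorem for quantum groups. For every finite-dimensional Lie
bialgebra, the Hochschild cohomology of its Etingof--Kazhdan quantization, taken
with an even associator, is isomorphic as an algebra to the Poisson cohomology
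of the dual formal group. In degree zero this identifies the center with the
algebra of Casimir functions.
\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification}: 17B37, 17B62, 16E40,
53D17, 53D55.

\tableofcontents

\section*{Introduction}

Let $\g$ be a finite-dimensional Lie bialgebra in characteristic zero. It
determines a formal Poisson group $G^*$, with Lie algebra $\g^*$. Once an
associator is chosen, the theorem of Etingof and Kazhdan \cite{EK1,EK2} also
attaches to it a Hopf algebra $U_\hbar(\g)$, which may be regarded as a
quantization of the algebra of functions on $G^*$.

When the cobracket vanishes, $G^*$ is the linear Poisson manifold $\g^*$ and
$U_\hbar(\g)$ is the enveloping algebra. Duflo's theorem \cite{Du} then
identifies the algebra of Casimir functions with the center. Kontsevich's
theorem on the cup product \cite{K,MT} gives an isomorphism of algebras between
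Poisson and Hochschild cohomology. Pevzner and Torossian \cite{PT} proved, as
Shoikhet had conjectured, that Duflo's formula computes it in every degree.

For an arbitrary cobracket the corresponding problem has remained open, to our
knowledge, even for the center. If $\g$ is quasitriangular, it can be quantized
by twisting $U(\g)[[\hbar]]$ \cite{EK1} and $G^*$ is formally linearizable
\cite{EEM}, so that one is brought back to the linear case. The centers of the
standard examples are known by direct computation \cite{Jo}. But a Poisson group
need not be linearizable \cite{CGR}. Kontsevich's theorem concerns his own
star-product on $G^*$, and we know of no general identification of that product
with the one of $U_\hbar(\g)$. The equivalence of categories of
\cite{EK6,ATL} leads to a linear isomorphism, through which the product still
involves the associator.

This note solves the problem for all $\g$ and in all degrees: for an even
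associator there is an isomorphism of graded algebras
$$
H^*_{\mathrm{Poisson}}(G^*)\simeq HH^*(U_\hbar(\g)).
$$
Since every quantized enveloping algebra arises from an even associator, the
result describes the Hochschild cohomology of all those with finite-dimensional
classical limit.

Our argument resembles that of \cite{PT}. There, one passes to the
Chevalley--Eilenberg complex, separates the contributions of the graphs, and
cancels them by a reflection symmetry, that of the Bernoulli polynomials. Only a
correction independent of the degree remains. Here chord diagrams replace
Kontsevich's graphs, and the symmetry is the evenness of the associator. The
cancellation itself (Lemmas \ref{cancel} and \ref{factor}) is an algebraic form
of the cabling theorem of Le and Murakami \cite{LM}; we include a proof. Duflo's
theorem was already related to associators in \cite{BLT,AT}. Our use of
commutative algebras in Drinfeld's category comes from \cite{EK1,LS,Se}.

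\section{Recollections and notation}

\subsection{The double and its smooth modules}

Let $k$ be a field of characteristic zero and $R=k[[\hbar]]$. We fix a Lie
bialgebra $(\g,\delta)$ over $R$, free of finite rank. A Lie bialgebra over $k$
gives one by extension of scalars. Let $\dd=\g\oplus\g^*$ be the double of
$(\g,\hbar\delta)$. Thus
\begin{equation}\label{br}
[\g^*,\g^*]\subset\hbar\g^*,\qquad [\g,\g^*]\subset\g^*+\hbar\g .
\end{equation}
For dual bases $(e_i)$ and $(e^i)$, the tensor
$t=\sum_i(e_i\ot e^i+e^i\ot e_i)$ is $\dd$-invariant.

Give $\g$ the order $0$, and give $\g^*$ and $\hbar$ the order $1$. By
(\ref{br}) this defines a decreasing algebra filtration $(I^N)$ of each
$U(\dd)^{\ot n}$. It is compatible with the coproduct $\Delta$, the antipode $S$
and the symmetrization map. We write $\hU_n$ for the completion. An element of
$\hU_n$ is \emph{invariant} if it commutes with the diagonal copy of $\dd$. We
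use the customary notation $w_{12}=w\ot1$, $w_{12,3}=(\Delta\ot1)(w)$, and so on.

A $\dd$-module $V$ is \emph{smooth} if it is topologically free over $R$ and
$\g^*$ acts locally nilpotently on $V/\hbar V$. Tensor products of such modules
are $\hbar$-adically completed. The ideal $I^N$ is generated as a left ideal by
finitely many monomials in $\hbar$ and $\g^*$. By induction on $j$, each vector
of $V/\hbar^jV$ is therefore killed by some $I^N$. Hence $\hU_n$ acts on a tensor
product of $n$ smooth modules.

\subsection{The algebra of functions on the dual group}

Symmetrization identifies the coalgebra $M_+=U(\dd)/U(\dd)\g$ with $S(\g^*)$.
Let $A$ be the module of linear forms $M_+\to R$ which are continuous for the
filtration of $M_+$ and the $\hbar$-adic topology. As an algebra, $A$ is the
$\hbar$-adic completion of $S(\g)$. It is our algebra of functions on $G^*$, in
exponential coordinates rescaled by $\hbar$. We denote its product by $m$. The
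character $\ev(a)=a(1)$ is $\g$-invariant.

The Lie algebra $\dd$ acts on $A$ by derivations. Modulo $\hbar$, the action of
$\g$ is the adjoint action and $e^i$ acts by $-\partial/\partial e_i$, so $A$ is
smooth. The invariant tensor $t$ kills $1\ot1\in M_+\ot M_+$, and therefore
\begin{equation}\label{mt}
m\circ t=0 .
\end{equation}

The Poisson bracket of $G^*$ is $\{a,b\}=\sum_i(e_ia)(e^ib)$. Modulo $\hbar$ it
is the Kirillov--Kostant bracket. The $e^i$ form a frame of invariant vector
fields, and $\g$ acts by the dressing fields. In this frame the Poisson complex,
with its exterior product, is the Chevalley--Eilenberg complex \cite{Lu}:
\begin{equation}\label{poisson}
H^*_{\mathrm{Poisson}}(G^*)=H^*(\g,A).
\end{equation}
In particular $A^{\g}$ is the algebra of Casimir functions.

\begin{lem}\label{recip}
For smooth modules $X$ and $V$, composition with $\ev\ot1$ is a bijection
$\Hom_\dd(X,A\ot V)\to\Hom_\g(X,V)$.
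\end{lem}

\begin{proof}
The module $A\ot V$ consists of the continuous maps $M_+\to V$. Frobenius
reciprocity gives $\Hom_\dd(X,\Hom_R(M_+,V))=\Hom_\g(X,V)$. The map attached to
$\psi\in\Hom_\g(X,V)$ sends $x$ to
$$
y\longmapsto\sum y_{(1)}\,\psi\big(S(y_{(2)})x\big),\qquad y\in U(\g^*)\simeq M_+ .
$$
Modulo $\hbar^j$, the $R$-module $U(\g^*)x$ is finitely generated, so both it and
its image under $\psi$ are killed by some $I^N$. This proves continuity in $y$.
\end{proof}

\subsection{Drinfeld's category}

An associator $\Phi(a,b)$ is the exponential of a Lie series without linear term
which satisfies the pentagon and hexagon equations \cite{Dr2}. We fix an
\emph{even} one:
\begin{equation}\label{even}
\Phi(-a,-b)=\Phi(a,b).
\end{equation}
Even associators exist over $\mathbb Q$ \cite{Dr2,BN}.

Since $t\in I^1$, the element $\Phi=\Phi(t_{12},t_{23})$ belongs to $\hU_3$. Smooth
modules form a braided monoidal category $\D$. Its tensor product and unit $R$
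are the usual ones. Its associativity constraint
$(X\ot Y)\ot Z\to X\ot(Y\ot Z)$ is $\Phi$. For the braiding we take the reverse
of Drinfeld's, namely $c=\sigma\circ e^{-t/2}$, where $\sigma$ is the flip. We omit
associativity constraints in formulas valid in any braided category.

For four objects consider the interchange map
$$
\tau=1\ot c_{V,Y}\ot1:(X\ot V)\ot(Y\ot W)\longrightarrow(X\ot Y)\ot(V\ot W).
$$
It makes $\ot:\D\times\D\to\D$ a monoidal functor \cite{JS}. With the associators
restored, it has the form $\tau=\sigma_{23}\circ T$. Here $T\in\hU_4$ is an invariant
element, given by a universal series in the $t_{ij}$, and
$T\equiv1-\frac12t_{23}$ modulo $I^2$.

By (\ref{mt}), $(A,m)$ remains associative and commutative in $\D$. Likewise, let
$M$ be the $\hbar$-adic completion of $U(\dd)/U(\dd)\g^*\simeq U(\g)$. It is smooth,
since $\g^*$ acts by zero modulo $\hbar$. Its coproduct satisfies
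$t\circ\Delta_M=0$, so $M$ is a coalgebra in $\D$.

\subsection{The quantization theorem of Etingof and Kazhdan}

Let $\K$ be the category of free $A$-modules in $\D$. We give it the same objects
as $\D$, with
$$
\Hom_\K(X,V)=\Hom_\dd(X,A\ot V).
$$
Since $A$ is commutative, $\K$ is monoidal. Composition and tensor product are
\begin{equation}\label{kleisli}
\beta\circ_\K\alpha=(m\ot1)(1\ot\beta)\alpha,\qquad
\alpha\ot_\K\beta=(m\ot1)\,\tau\,(\alpha\ot\beta).
\end{equation}
The unit of $A$ gives a monoidal functor $\D\to\K$. Put
$$
F(V)=\Hom_\K(M,V),\qquad J(v\ot v')=(v\ot_\K v')\circ_\K\Delta_M .
$$
The maps $J:F(V)\ot F(W)\to F(V\ot W)$ are natural on $\K$ and compatible with
associativity.

Lemma \ref{recip} identifies $F(V)$ with $V$, naturally on $\D$. The morphism
attached to $v\in V$ sends $1\in M$ to the unique $\g^*$-invariant vector
$\tilde v\in A\ot V$ with $(\ev\ot1)\tilde v=v$. Let $a\mapsto\bar a$ be the projection
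of $U(\dd)$ onto $U(\g^*)$ along $\g U(\dd)$. Then
$(\ev\ot1)(a\ot b)\tilde v=bS(\bar a)v$. Writing $T=\sum a\ot b\ot a'\ot b'$, we see
that $J$ is the action of
\begin{equation}\label{J}
\sum bS(\bar a)\ot b'S(\bar a')\equiv1+\tfrac12\sum_ie_i\ot e^i \pmod{I^2}.
\end{equation}
It is therefore invertible.

Set $H=F(M)$, with product $hh'=h'\circ_\K h$ and coproduct
$\Delta_H(h)=J^{-1}(\Delta_M\circ_\K h)$. The algebra $H$ acts on $F(V)$ by
$h\cdot v=v\circ_\K h$. The naturality of $J$ shows that $J$ is $H$-linear. Thus $F$ is
a tensor functor from $\K$ to $H$-modules.

\begin{thm}[\cite{EK1,EK2}, see also \cite{EE}]\label{EK}
These formulas make $H$ a quantized enveloping algebra, denoted $U_\hbar(\g)$,
with classical limit $\g/\hbar\g$. Every quantized enveloping algebra with
finite-dimensional classical limit is isomorphic to $U_\hbar(\g)$ for some Lie
bialgebra $\g$ over $R$.
\end{thm}

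Etingof and Kazhdan use the full dual of $M_+$ in place of $A$. This gives the same
formulas, since $F(V)\simeq V$ in both settings.

\section{Duflo isomorphism for quantum groups}

\subsection{Quantization of the Poisson--Lie bracket}

The product $F(m)\circ J$ makes $F(A)$ an $H$-module algebra. Let $H_{\ad}$ be the
algebra $H$ with the action $h\cdot x=\sum h_{(1)}xS(h_{(2)})$. The following is a
form of the compatibility of quantization with duality ({\it cf.} \cite{EG}).

\begin{lem}\label{adjoint}
There is an isomorphism of $H$-module algebras $\phi:F(A)\to H_{\ad}$. Modulo
$\hbar$ it is a filtered map $S(\g)\to U(\g)$ whose associated graded is the identity.
\end{lem}

\begin{proof}
The braiding $c_{V,N}$ is natural in $N$ for the morphisms of $\K$. Indeed, for
$\beta:N\to A\ot N'$ this is the identity
$$
(1\ot c_{V,N'})(c_{V,A}\ot1)(1\ot\beta)=(\beta\ot1)\,c_{V,N}.
$$
The identity map of $A$ defines $e\in\Hom_\K(A,R)$, and $e\circ_\K m=e\ot_\K e$. Put
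$$
\rho_N=(1_N\ot_\K e)\circ_\K c_{A,N}\in\Hom_\K(A\ot N,N).
$$
This morphism is natural in $N\in\K$. By the hexagon axiom and the
multiplicativity of $e$, it is a unital action of $A$ on $N$. Its underlying map
$A\ot N\to A\ot N$ is $c_{N,A}c_{A,N}=e^{-t}$.

Take $N=M$ and apply $F$. We obtain an $H$-linear action $F(A)\ot H\to H$. It
commutes with $\End_\K(M)$, that is, with right multiplications. Hence it has the
form $a\ot h\mapsto\phi(a)h$ for an algebra homomorphism $\phi$. The $H$-linearity
reads $h\phi(a)=\sum\phi(h_{(1)}\cdot a)h_{(2)}$, which means that $\phi$ is
equivariant for the adjoint action.

It remains to compute $\phi$ modulo $\hbar$. The element $\phi(a)$ is obtained from
$$
\tilde a\ot(1\ot1)\in(A\ot A)\ot(A\ot M)
$$
by applying in turn $\tau$, $m\ot1$, $1\ot e^{-t}$, $\Phi^{-1}$, $m\ot1$ and $\ev\ot1$.
Filter $A/\hbar A$ and $M/\hbar M$ by degree, and their tensor products by total degree.
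Between two copies of $A$, the operator $t$ lowers the degree. Between a copy of
$A$ with variable $y$ and $\operatorname{gr}M$ with variable $\mu$, it induces
$-\mu\cdot\partial_y$. These induced operators commute, so all associators induce the
identity, and so does $T$.

Now $\tilde a(x,y)=a(y-x)$. The operator $1\ot e^{-t}$ changes its leading term into
that of $a(y-x+\mu)$, and the last two maps set $x=y=0$. Thus the associated graded
of $\phi$ modulo $\hbar$ is the identity. In particular $\phi$ is bijective.
\end{proof}

\subsection{Comparison of the Chevalley--Eilenberg and Hochschild complexes}

Hochschild cochains of $H$ are taken $R$-multilinear. As for any Hopf algebra,
there is an isomorphism of graded algebras ({\it cf.} \cite{GK})
\begin{equation}\label{hopf}
HH^*(H)\simeq\Ext^*_H(R,H_{\ad}).
\end{equation}
On cochains it sends $f$ to
$\sum f(h^1_{(1)},\dots,h^i_{(1)})\,S(h^1_{(2)}\cdots h^i_{(2)})$. The right-hand side of
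(\ref{hopf}) and its product can be computed with any $R$-split free resolution of
$R$ and any diagonal map on it.

Let $P_i$ be the $\hbar$-adic completion of
$U(\dd)\ot_{U(\g^*)}\bigwedge^i(\dd/\g^*)$. These modules form the standard complex
of $\dd$ relative to $\g^*$. Modulo $\hbar$, $\g^*$ acts on them by zero, so they are
smooth. For a smooth module $N$, the complex $\Hom_\dd(P,N)$ is the subcomplex of
relative cochains in $C^*(\dd,N)$. The usual diagonal $\Delta_P:P\to P\ot P$ is
$\dd$-linear and induces the exterior product $\wedge$ of cochains.

As a complex of $\g$-modules, $P$ is the completed Chevalley--Eilenberg resolution
$U(\g)\ot\bigwedge\g$. Consider the chain map
$$
r:C^*(\dd,A\ot V)\longrightarrow C^*(\g,V)
$$
which restricts the arguments to $\g$ and applies $\ev\ot1$ to the values. By Lemma
\ref{recip}, it maps the subcomplex $\Hom_\K(P,V)$ isomorphically onto $C^*(\g,V)$.

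\begin{lem}\label{resol}
The complex $F(P)$ is an $R$-split resolution of $R$ by free $H$-modules of finite
rank, and $F:\Hom_\K(P,V)\to\Hom_H(F(P),F(V))$ is an isomorphism.
\end{lem}

\begin{proof}
As a complex of $R$-modules $F(P)$ is $P$, so it is a split resolution. Let $X$ and $Y$
be smooth modules on which $\g^*$ acts by zero modulo $\hbar$. The reduction of a
$\dd$-map $X\to A\ot Y$ takes values in the $\g^*$-invariants, which are $1\ot Y$. The
associator fixes $1\ot1\ot y$. For such modules, therefore, the bijections of Lemma
\ref{recip} respect composition modulo $\hbar$.

An isomorphism of $\g$-modules between $P_i$ and a finite sum of copies of $M$ thus
gives morphisms of $\K$ which are inverse to each other modulo $\hbar$. By
completeness they are isomorphisms. Both remaining assertions are clear for $M$,
and so they hold for $P_i$.
\end{proof}

We obtain linear isomorphisms, natural on $\D$,
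$$
\Xi_V:H^*(\g,V)\longrightarrow\Ext^*_H(R,F(V)).
$$
We regard the cup product of classes with values in $F(V)$ and $F(W)$ as a class
with values in $F(V\ot W)$, by means of $J$. Take $J^{-1}F(\Delta_P)$ as the diagonal of
$F(P)$. For $\alpha\in\Hom_\K(P_i,V)$ and $\beta\in\Hom_\K(P_j,W)$, the naturality of $J$
and (\ref{kleisli}) give
\begin{equation}\label{cup}
F(\alpha)\cup F(\beta)=F\big((m\ot1)\,\sigma_{23}\,T(\alpha\wedge\beta)\big).
\end{equation}
The next three subsections remove $T$ from this formula.

\subsection{The diagrams occurring in the cup product}

The element $T=\sum a\ot b\ot a'\ot b'$ is a series of chord diagrams on four strands.
Joining the first strand to the second, and the third to the fourth, gives its
\emph{weight}
\begin{equation}\label{weight}
w=\sum bS(a)\ot b'S(a')\in\hU_2 .
\end{equation}
It is invariant and congruent to $1$ modulo $I^1$. In cohomology only the weight
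matters, whatever the degrees.

\begin{lem}\label{slide}
Let $\alpha\in C^i(\dd,X\ot V)$ and $\beta\in C^j(\dd,Y\ot W)$ be cocycles. Then
$T(\alpha\wedge\beta)$ and $w_{24}(\alpha\wedge\beta)$ are cohomologous.
\end{lem}

\begin{proof}
Let $(x_l)$ be a basis of $\dd$. In $U(\dd)^{\ot2}$ we have
$$
a\ot b=\sum\big(1\ot bS(a_{(2)})\big)\Delta(a_{(1)}).
$$
Moreover, symmetrization gives a decomposition
$y=\varepsilon(y)+\sum_ly_lx_l$ of each $y\in U(\dd)$, where $\varepsilon$ is the counit
and the map $y\mapsto\sum_ly_l\ot x_l$ is continuous and $\ad$-equivariant. Insert it for
$y=a_{(1)}$. The term coming from $\varepsilon$ is $1\ot bS(a)$. Doing this in the first two
factors of $T$, and then in the last two, we obtain
\begin{equation}\label{theta}
T-w_{24}=\sum_l\theta_l\,\Delta(x_l)_{12}+\sum_l\theta'_l\,\Delta(x_l)_{34},
\end{equation}
where $\sum\theta_l\ot x_l$ and $\sum\theta'_l\ot x_l$ are invariant in $\hU_4\ot\dd$.

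Put $N=X\ot V$ and $N'=Y\ot W$. If $i=0$, the first sum in (\ref{theta}) kills
$\alpha\wedge\beta$. If $i>0$, define $\alpha^\flat\in C^{i-1}(\dd,\Hom_R(\dd,N))$ by
$$
\alpha^\flat(y_1,\dots,y_{i-1})(x)=\alpha(x,y_1,\dots,y_{i-1}).
$$
Cartan's formula and $d\alpha=0$ give
$$
(d\alpha^\flat)(y_1,\dots,y_i)(x)=x\cdot\alpha(y_1,\dots,y_i).
$$
By invariance, the map
$$
\Theta:\Hom_R(\dd,N)\ot N'\to N\ot N',\qquad
\lambda\ot n'\mapsto\sum_l\theta_l\big(\lambda(x_l)\ot n'\big)
$$
is $\dd$-linear. The first sum in (\ref{theta}), applied to $\alpha\wedge\beta$, is therefore
the coboundary of $\Theta(\alpha^\flat\wedge\beta)$. The second sum is treated in the same
way with $\beta^\flat$.
\end{proof}

Take $X=Y=A$, and apply the chain maps $(m\ot1)\sigma_{23}$ and $r$. Since $\ev$ is
multiplicative, formula (\ref{cup}) becomes
\begin{equation}\label{twisted}
\Xi_V(\xi)\cup\Xi_W(\eta)=\Xi_{V\ot W}\big(w\cdot(\xi\wedge\eta)\big)
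\end{equation}
for all $\xi\in H^*(\g,V)$ and $\eta\in H^*(\g,W)$.

\subsection{Cancellation of the associators}

This is the only place where (\ref{even}) is used.

\begin{lem}\label{cancel}
The weight satisfies
\begin{equation}\label{eqs}
w_{21}=w,\qquad \Phi\,w_{12,3}\,w_{12}=w_{1,23}\,w_{23}\,\Phi .
\end{equation}
\end{lem}

\begin{proof}
Replace $t$ by $st$, with $s$ a formal variable. The coefficient of $s^N$ in each
expression lies in $I^N$, so it suffices to prove the identities in
$U(\dd)^{\ot n}[[s]]$. Extend scalars to the fraction field of $R$. Finite-dimensional
modules separate the elements of an enveloping algebra \cite[2.5.7]{Di}. We may thus
work in Drinfeld's category of such modules, with $s$ as deformation parameter.

Let $z\in X\ot V$ and $z'\in Y\ot W$ be invariant vectors, seen as morphisms from the
unit object. Put
$$
z\bullet z'=\sigma_{23}(z\ot z'),\qquad z*z'=\tau(z\ot z').
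$$
Invariance gives $(a\ot b)z=(1\ot bS(a))z$, and hence $z*z'=w_{V,W}(z\bullet z')$. For
$X=V^*$ and $z$ the canonical vector, $(1\ot b)z$ determines the action of $b$ on $V$.
Identities can therefore be tested on such vectors.

The naturality of the braiding with respect to $z'$ shows that both
$$
(c_{Y,X}\ot1)(z'*z)\quad\text{and}\quad(1\ot c_{V,W})(z*z')
$$
are equal to $(1_X\ot z'\ot1_V)\circ z$. As $(S\ot S)t=t$, this gives
$w_{21}e^{-st/2}=e^{-st/2}w$. If $C$ is the Casimir element of $\dd$, then
$2t=\Delta(C)-C\ot1-1\ot C$. So $t$ commutes with invariant elements, and $w_{21}=w$.

Let $z''\in Z\ot L$ be a third invariant vector. Since $\tau$ is a monoidal structure on
the tensor product, and the associator fixes $z\ot z'\ot z''$, we have
$$
(\Phi_{X,Y,Z}\ot\Phi_{V,W,L})\big((z*z')*z''\big)=z*(z'*z'').
$$
The operator $\Phi_{X,Y,Z}$ commutes with operators on $V\ot W\ot L$. On
$z\bullet z'\bullet z''$ it acts as $S^{\ot3}(\Phi)_{V,W,L}$. Hence
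$$
\Phi\,w_{12,3}\,w_{12}\,S^{\ot3}(\Phi)=w_{1,23}\,w_{23}.
$$
The anti-automorphism $S^{\ot3}$ fixes $t_{12}$ and $t_{23}$. It multiplies a Lie monomial
of degree $j$ in these elements by $(-1)^{j-1}$. By (\ref{even}) only even degrees occur in
$\log\Phi$, so $S^{\ot3}(\Phi)=\Phi^{-1}$.
\end{proof}

\subsection{Factorization of the weight}

For an invertible central element $u$ of $\hU_1$, write
$\partial u=\Delta(u)(u^{-1}\ot u^{-1})$.

\begin{lem}\label{factor}
There is a central element $u\in\hU_1$, congruent to $1$ modulo $I^1$, such that
$w=\partial u$.
\end{lem}

\begin{proof}
The element $\partial u$ is symmetric and commutes with all invariant elements of $\hU_2$.
Moreover $(\partial u)_{12,3}$ commutes with $w_{12}$, and $(\partial u)_{1,23}$ with $w_{23}$.
Finally
$$
(\partial u)_{12,3}(\partial u)_{12}=(\partial u)_{1,23}(\partial u)_{23}
=(\Delta\ot1)\Delta(u)\cdot(u^{-1})^{\ot3}
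$$
commutes with $\Phi$. Multiplication by $\partial u$ therefore preserves the set of invariant
solutions of (\ref{eqs}).

Let $1+\ell$ be such a solution, with $\ell\in I^N$ and $N\geq1$. Symmetrization is an
equivariant isomorphism of filtered coalgebras. Through it we view $\ell$ as a series of
polynomial functions on $\dd^*\times\dd^*$. Since $\Phi\equiv1$ modulo $I^1$, equations
(\ref{eqs}) say that $\ell$ is symmetric and that
$$
\ell(x+y,z)+\ell(x,y)\equiv\ell(x,y+z)+\ell(y,z)\pmod{I^{N+1}}.
$$
In characteristic zero a symmetric polynomial cocycle has the form $v(x+y)-v(x)-v(y)$.
If $\ell_j$ is the component of polynomial degree $j$, one can take
$$
v(x)=-\ell_0+\sum_{j\geq2}\frac1j\,
\frac{d}{d\epsilon}\,\ell_j(x,\epsilon x)\Big|_{\epsilon=0}.
$$
This formula is equivariant and preserves the filtration. Applied to our $\ell$, it gives
a central element $v\in I^N$ such that $\partial(1+v)\equiv1+\ell$ modulo $I^{N+1}$.

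We divide by $\partial(1+v)$ and repeat, starting from $w$. The product of the successive
elements $1+v$ converges to the required $u$.
\end{proof}

\noindent{\it Remark.} The element $u$ plays the role of Duflo's factor. Indeed, $we^{-t/2}$
is the value of two nested cups, which compares the dual of a tensor product with the
tensor product of the duals \cite{Dr1}. By the cabling theorem of \cite{LM} one may
take $u=\nu^{1/2}e^{C/4}$, where $\nu$ is the Kontsevich integral of the unknot. By the
wheels formula \cite{BLT}, $\nu$ is the symmetrization of
$$
\det\nolimits_\dd\left(\frac{\sinh(\ad x/2)}{\ad x/2}\right)^{1/2},
$$
with $\dd^*$ identified with $\dd$. The proofs do not use this expression.

\subsection{Conclusion}

Being central, $u$ acts on every smooth module by an automorphism. Define the
\emph{Duflo map} by
$$
\Psi_V(\xi)=\Xi_V(u\cdot\xi),\qquad\xi\in H^*(\g,V).
$$
Formula (\ref{twisted}) and Lemma \ref{factor} give
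\begin{align*}
\Psi_V(\xi)\cup\Psi_W(\eta)
&=\Xi_{V\ot W}\big(w\,(u\ot u)\cdot(\xi\wedge\eta)\big)\\
&=\Xi_{V\ot W}\big(\Delta(u)\cdot(\xi\wedge\eta)\big)=\Psi_{V\ot W}(\xi\wedge\eta).
\end{align*}
Since $\Psi$ is natural, we have proved the following statement with coefficients.

\begin{thm}\label{coeff}
The isomorphisms $\Psi_V:H^*(\g,V)\to\Ext^*_H(R,F(V))$ respect cup products. In
particular, $\Psi_B$ is an isomorphism of graded algebras for every algebra $B$ of $\D$.
\end{thm}

Take $B=A$ and combine this with (\ref{poisson}), Lemma \ref{adjoint} and (\ref{hopf}).
We arrive at the main result.

\begin{thm}\label{main}
Let $\g$ be a Lie bialgebra over $k[[\hbar]]$, free of finite rank, and let $U_\hbar(\g)$ be
its Etingof--Kazhdan quantization for an even associator. The Duflo map gives an
isomorphism of graded $k[[\hbar]]$-algebras
$$
H^*_{\mathrm{Poisson}}(G^*)\ \xrightarrow{\ \sim\ }\ HH^*(U_\hbar(\g)).
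$$
In degree zero it is the isomorphism $a\mapsto\phi(u\cdot a)$ from the algebra of Casimir
functions of $G^*$ onto the center of $U_\hbar(\g)$.
\end{thm}

For $\delta=0$ the two algebras are those compared in \cite{K,PT}. The theorem concerns the
cup product, and we make no assertion about the Gerstenhaber bracket. Theorem \ref{EK}
extends its range as follows.

\begin{cor}
Let $H$ be any quantized enveloping algebra with finite-dimensional classical limit. There
is a Lie bialgebra $\g$ over $k[[\hbar]]$ deforming this limit such that
$HH^*(H)\simeq H^*_{\mathrm{Poisson}}(G^*)$ as graded algebras.
\end{cor}

This includes the quantizations defined by associators which are not even. For these,
$\g$ may differ from the initial bialgebra by terms of positive order in $\hbar$.

There is also a global statement. Let $K$ be a connected affine algebraic Poisson group over
$k$, with Lie algebra $\mathfrak k$, and take $\g=\mathfrak k^*[[\hbar]]$. The double of
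$\mathfrak k^*$ acts on $\mathcal O(K)$ by invariant fields and dressing fields, and $\dd$ is
its subalgebra $\g\oplus\hbar\,\mathfrak k[[\hbar]]$ after extension of scalars. Thus
$B=\mathcal O(K)[[\hbar]]$ is a smooth module. Taylor expansion at the identity,
$b\mapsto b(\exp\hbar\xi)$, embeds it in $A$ as a $\dd$-algebra. By (\ref{J}), the product
$\star=m\circ J$ of $F(B)$ is a star-product quantizing $K$ ({\it cf.} \cite{LS}).

\begin{cor}
The center of $(\mathcal O(K)[[\hbar]],\star)$ is isomorphic as an algebra to $Z[[\hbar]]$,
where $Z$ is the Poisson center of $\mathcal O(K)$.
\end{cor}

\begin{proof}
The map $\phi$ embeds $F(B)$ in $H_{\ad}$, so the $H$-invariants of $F(B)$ are central.
Conversely, choose $b_i\in\mathcal O(K)$ vanishing at the identity, with differential $e_i$
there. By Lemma \ref{adjoint}, $\hbar^{-1}\phi(b_i)$ is congruent modulo $\hbar$ to $e_i$ plus a
constant. These elements generate $H$ topologically. A central element of $F(B)$ is therefore
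central in $H$, hence $H$-invariant. Theorem \ref{coeff} in degree zero now identifies the
center with $B^{\g}=Z[[\hbar]]$.
\end{proof}

\end{document}
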